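\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem*{nota*}{Notation}
\numberwithin{equation}{section}

\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\IM}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sD}{\mathsf{D}}
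\newcommand{\les}{\lesssim}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medbreak\noindent\textbf{#1}}

\title{A basin with an absorbing beach reproduces the open sea}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider three-dimensional gravity waves on deep water in a square basin of side $2L$,
damped near the walls by an external pressure. We prove that every dispersive solution of the
nonlinear equations in the open sea, whatever its amplitude, is reproduced outside the beach with an error
$O(L^{-\gamma})$, uniformly for all time, by a global solution in the basin which tends to rest.
For small localized data the result is unconditional, and the smallness threshold does not depend on $L$.
\end{abstract}

\maketitle

\section{Introduction}

Waves that travel on an open sea are computed in bounded boxes and measured in basins with walls.
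In both cases the boundary is lined with an absorbing zone, called a beach or a sponge layer, and what is
seen in the rest of the domain is taken to be what would happen at sea. For potential flows a common
device is the pneumatic beach, in which a pressure applied to the free surface works against its motion
(see Larsen and Dancy~\cite{LD} and Cao, Beck and Schultz~\cite{CBS}).
The aim of this paper is to justify this method for the full nonlinear equations.

A beach has to meet three requirements:
\begin{enumerate}
\item the damped solution exists for all time;
\item its energy tends to zero;
\item outside the beach it remains close to the open-sea solution, including at the late times when
waves reflected by the walls, or by the beach itself, come back.
\end{enumerate}
The third requirement is the reason why beaches are built.

The nonlinear analysis was begun by Alazard~\cite{A1}. For two-dimensional gravity waves in a tank he
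found a pressure law for which the Cauchy problem is locally well-posed, and he estimated the decay of
the energy by the multiplier method, assuming that the solution exists for a long time and keeps its
frequency localization. He treated surface tension in~\cite{A2}, and the method has been carried over to
constant vorticity by Ding and Zhao~\cite{DZ} and to hydroelastic waves by Li and Yang~\cite{LY}.
Moon~\cite{Mo} studied the local Cauchy problem with damping and surface tension. Alazard, Marzuola and
Wang~\cite{AMW} obtained sharp polynomial decay rates for linear models, and pointed out that their results
do not address reflection. Non-reflecting boundaries have been designed for the linearized
equations~\cite{CI,JKR} and for the nonlinear Schr\"odinger equation~\cite{SS}. We know of no previous result
on the third requirement for nonlinear water waves.

The main obstacle is uniformity in the size $L$ of the basin. To gain accuracy one has to let $L$ tend to
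infinity while the data are fixed. The beach then needs a time of order $L$ to act, so an argument
based on damping alone is limited to data whose size tends to zero with $1/L$. Dispersion gives global small
solutions in the open sea, by the theorems of Germain, Masmoudi and Shatah~\cite{GMS} and
Wu~\cite{W2} (see Ifrim, Pineau and Tataru~\cite{IPT} for nonlocalized data). But it stops when the waves fill
the basin, and the lifespans obtained by Zheng~\cite{Z} on a large torus are powers of $L$.

We combine the two mechanisms and prove all three properties, for three-dimensional waves on deep water
and an explicit dissipative pressure law. Nothing is assumed about the solution in the basin.
The hypothesis is that the wave which one wants to simulate exists in the open sea and disperses there.

\subsection*{Organization of the paper}
The results are stated in Section~\ref{S:main}. Section~\ref{S:Cauchy} contains the local theory for waves of
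finite amplitude. In Section~\ref{S:strategy} we describe the argument and state three estimates which are
uniform in $L$. The main theorem is deduced from them in Section~\ref{S:proof}. The two nonlinear estimates
are proved in Section~\ref{S:small}, and the linear one in Appendix~\ref{S:linear}.

\section{Main results}\label{S:main}

\subsection{The equations}
The fluid is incompressible, irrotational and infinitely deep. Gravity is normalized to $1$ and there is no
surface tension. The fluid occupies the region $y<\eta(t,x)$, where $x$ ranges over $\R^2$ (the open sea) or over
$Q_L=(-L,L)^2$ (the basin). The velocity potential $\phi$ is harmonic, its gradient vanishes at
infinite depth, and its normal derivative vanishes on the walls. Set $\psi=\phi|_{y=\eta}$ and
$G(\eta)\psi=(\partial_y\phi-\nabla\eta\cdot\nabla\phi)|_{y=\eta}$, where $\nabla=\nabla_x$. With an external pressure $P$, the equations are
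\begin{equation}\label{WW}
\left\{
\begin{aligned}
&\partial_t\eta=G(\eta)\psi,\\
&\partial_t\psi+\eta+\frac12|\nabla\psi|^2
-\frac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)}=-P.
\end{aligned}\right.
\end{equation}
We write
\[
\Lambda=|D|^{1/2},\qquad u=\eta+i\Lambda\psi,\qquad \cH=\frac12\int\big(\eta^2+\psi\, G(\eta)\psi\big)\,dx .
\]

As in~\cite{A1}, the walls are handled by reflection. Let $\Gamma$ be the group generated by the reflections
in the four sides of $Q_L$. A function on $Q_L$ is identified with its $\Gamma$-invariant extension,
which lives on the torus $\T=(\R/4L\mathbb{Z})^2$, and it is called smooth if this extension is $C^\infty$.
Solutions in the basin are the $\Gamma$-invariant solutions of~\eqref{WW} on $\T$.

\subsection{Choice of the external pressure}
Fix $\delta\in(0,1)$, as small as one likes, and a smooth function $\chi_0\ge0$ on $Q_1$ which vanishes on
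$Q_{1-\delta}$ and equals $1$ near $\partial Q_1$. Set $\chi(x)=\chi_0(x/L)$. The square $W_L=Q_{(1-\delta)L}$ is the
working area and its complement is the beach. We take
\begin{equation}\label{law}
P=\cP\,\partial_t\eta,\qquad \cP=\sigma\,\chi\,(L^{-2}-\Delta)^{-3/4}\chi,\qquad
\sigma=\frac AL,\qquad A=(\log L)^2 .
\end{equation}
The pressure is supported in the beach, and it is computed from the motion of the surface in the beach only.
It dissipates energy, since
\[
\frac{d\cH}{dt}=-\int P\,\partial_t\eta\,dx=-\sigma\big\|(L^{-2}-\Delta)^{-3/8}(\chi\,\partial_t\eta)\big\|_{L^2}^2 .
\]
There are two reasons for the order $-3/2$. It makes $P$ a source term in the energy estimates, as is the pressure
of~\cite{A1}. Moreover a linear wave of wave number $k$ is damped at the rate $\frac12\sigma\chi^2k^{-1/2}$ and travels
at the speed $\frac12k^{-1/2}$, so that the attenuation along a ray is the same for all wavelengths.

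\subsection{Convergence to the open sea}
Throughout the paper $M\ge6$ is an even integer, $N\ge200+4M$ is a multiple of $4$, and $\jp t=(1+t^2)^{1/2}$.

\begin{defi}\label{D:disp}
Let $(\eta^\infty,\psi^\infty)$ be a solution of~\eqref{WW} on $[0,\infty)\times\R^2$ with $P=0$, $\psi^\infty(t)\in L^4$, and
initial data $(\eta_0,\psi_0)$. It is \emph{dispersive}, with bound $C_0$, if $\|(\eta_0,\psi_0)\|_{H^{N+3}}\le C_0$ and, for all $t\ge0$,
\[
\jp t\|u^\infty(t)\|_{W^{4,\infty}}+\jp t^{-1/100}\|u^\infty(t)\|_{H^N}+\jp t^{-2}\|\jp x u^\infty(t)\|_{L^2}\le C_0 .
\]
\end{defi}

The bound $C_0$ need not be small. Our main result is the following.

\begin{theo}\label{T:main}
For every $C_0$ there are positive constants $L_0,C,\gamma$, depending only on $C_0,M,N,\delta,\chi_0$, with the following
property. Let $L\ge L_0$ and let $\eta_0,\psi_0\in C_c^\infty(Q_L)$, with $\int\eta_0\,dx=0$, be the data of a dispersive solution
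$(\eta^\infty,\psi^\infty)$ with bound $C_0$. Then the problem~\eqref{WW}--\eqref{law} in the basin, with the same data, has a unique
smooth solution $(\eta,\psi)$ on $[0,\infty)$, and for all $t\ge0$
\begin{gather}
\|u(t)\|_{H^{N-1}(Q_L)}\le C,\label{main1}\\
\cH(t)\le C(\log L)^C\,(1+t/L)^{-2M},\label{main2}\\
\|\eta(t)-\eta^\infty(t)\|_{L^2(W_L)}+\|\nabla\psi(t)-\nabla\psi^\infty(t)\|_{L^2(W_L)}\le CL^{-\gamma}.\label{main3}
\end{gather}
\end{theo}

\begin{coro}\label{C:small}
There are $N'$ and $\varepsilon_0,L_0,C,\gamma>0$ such that the conclusions of Theorem~\ref{T:main} hold for all $L\ge L_0$ and all
$\eta_0,\psi_0\in C_c^\infty(Q_L)$ with $\int\eta_0\,dx=0$ and $\|\jp x^2(\eta_0,\psi_0)\|_{H^{N'}}\le\varepsilon_0$.
\end{coro}

\begin{proof}
Let $\delta'\le1/100$ be small and $n\ge N+3$ large. The main theorem of~\cite{GMS} states that, if $u_0$ is small in
$W^{6,1}\cap H^{n}\cap L^2(|x|^2dx)$, then the open-sea solution is global and
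\[
\jp t\|u^\infty\|_{W^{4,\infty}}+\jp t^{-\delta'}\big(\|u^\infty\|_{H^{n}}+\|xe^{it\Lambda}u^\infty\|_{L^2}\big)+\|u^\infty\|_{L^2}\le1 .
\]
It applies if $N'=n+1$. Hardy's inequality gives $\|xu^\infty\|_{L^2}\le C\jp t\|\jp xe^{it\Lambda}u^\infty\|_{L^2}$, so this solution is dispersive
with an absolute bound.
\end{proof}

\begin{rema}
$(i)$ The norms in~\eqref{main3} are taken over the whole working area, up to the edge of the beach, and are not divided by its
size. Without a beach the reflected waves would also have a small amplitude, but they would carry all the energy.

$(ii)$ By scaling, the theorem also describes a basin of fixed size and waves of length $1/L$ with a fixed steepness.

$(iii)$ For large data, dispersion in the open sea is a hypothesis, and we do not say which data satisfy it.
The exponent $\gamma$ given by the proof is very small. The argument uses the decay rate of three-dimensional waves on deep
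water, and it does not cover the two-dimensional tank of finite depth considered in~\cite{A1}.
\end{rema}

\section{Study of the Cauchy problem}\label{S:Cauchy}

\begin{nota*}
Implicit constants never depend on $L$ or $t$, and $L$ is always large. We write $G=G(\eta)$ and $\|\cdot\|_q=\|\cdot\|_{L^q}$.
For $\lambda\in2^{\mathbb Z}$, $h_\lambda$ is the Littlewood--Paley piece of $h$ at frequency $\lambda$. On $\T$, negative powers of $|D|$
vanish on constants, and solutions in the basin satisfy $\int\eta\,dx=0$.
\end{nota*}

On the torus with $L=1$, the operator $\chi_0\jp D^{-3/2}\chi_0$ is pseudodifferential, with principal symbol $\chi_0^2|\xi|^{-3/2}$.
Rescaling, we get for $1<q<\infty$ and $s\ge0$
\begin{equation}\label{P1}
\big\||D|^\alpha\cP|D|^\beta h\big\|_{W^{s,q}}\les\sigma L^{3/2-\alpha-\beta}\|h\|_{W^{s,q}}
\qquad(\alpha,\beta\ge0,\ \alpha+\beta\le3/2).
\end{equation}
Also, $|D|^{2N}\chi_0\jp D^{-3/2}\chi_0-|D|^{N-3/4}\chi_0^2|D|^{N-3/4}$ has order $2N-5/2$. Hence, if $h$ has mean zero,
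\begin{equation}\label{P2}
\int h\,|D|^{2N}\cP h\,dx\ge-C\sigma L^{-1}\|h\|_{H^{N-5/4}}^2 .
\end{equation}

\subsection{Some identities}
Set $\zeta=\nabla\eta$ and $\cB=(1+|\zeta|^2)^{-1}(G+\zeta\cdot\nabla)$. Thus $\cB h$ is the trace of the vertical derivative of the
harmonic extension $\tilde h$ of $h$. The velocity at the surface and the Taylor coefficient are
\[
B=\cB\psi,\qquad V=\nabla\psi-B\zeta,\qquad a=1+D_tB,\qquad\text{where } D_t=\partial_t+V\cdot\nabla .
\]
We use the following classical formulas (see Lannes~\cite{La} and Alazard, Burq and Zuily~\cite{ABZ}):
\begin{gather}
G'(\eta)[b]\psi=-G(bB)-\dv(bV)=-[G,b]B-\nabla b\cdot V,\label{shape}\\
GB=-\dv V,\qquad D_t\zeta=GV+\zeta\, GB,\qquad D_tV+a\zeta=-\nabla P.\label{ABZ}
\end{gather}
Since $\partial_t\phi$ is harmonic, with trace $-P-\eta-\frac12(|V|^2+B^2)$, we also have
\begin{equation}\label{a}
a=(1-\cB\eta)+\Big(V\cdot\cB V+B\,\cB B-\tfrac12\cB(|V|^2+B^2)\Big)-\cB P .
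\end{equation}

All our energy estimates concern systems of the form
\begin{equation}\label{model}
D_tf=Gg+F_1,\qquad D_tg+af=F_2 .
\end{equation}
The energy $E(f,g)=\int(af^2+g\,Gg)\,dx$ satisfies
\begin{equation}\label{dE}
\frac{dE}{dt}=\int\Big((D_ta+a\dv V)f^2+g\,\cS g+2afF_1+2F_2\,Gg\Big)dx,
\end{equation}
where $\cS=[D_t,G]+(\dv V)G$ is symmetric. Differentiating $\iint|\nabla_{x,y}\tilde g|^2$ along the flow shows that
$\int g\,\cS g=-2\iint\nabla^2_{x,y}\phi\,(\nabla_{x,y}\tilde g,\nabla_{x,y}\tilde g)$. By the maximum principle, if $\zeta$, $a$ and $1/a$ are bounded,
\begin{equation}\label{dE2}
\frac{d}{dt}E^{1/2}\les\big(\|D_ta\|_\infty+\|\nabla(V,B)\|_\infty\big)E^{1/2}+\|F_1\|_2+\|\Lambda F_2\|_2 .
\end{equation}

The system~\eqref{model} arises in two ways. First, suppose that $(\dot\eta,\dot\psi)$ solves the linearization of~\eqref{WW}, at fixed pressure, with
source terms $(R_1,R_2)$. Then by~\eqref{shape} we have~\eqref{model} with
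\begin{equation}\label{lin}
f=\dot\eta,\qquad g=\dot\psi-B\dot\eta,\qquad F_1=R_1-f\dv V,\qquad F_2=R_2-BR_1 .
\end{equation}
Second, let $\sD=\Delta^{N/2-1}\nabla$ and, following~\cite{ABZ}, set
\begin{equation}\label{top}
f=\sD\cdot\zeta=|D|^N\eta,\qquad g=\sD\cdot V+\zeta\cdot\sD B .
\end{equation}
Applying $\sD$ to~\eqref{ABZ} and to $D_tB=a-1$, we get~\eqref{model} with sources $F_1$ and $F_2-|D|^NP$, where, summing over $i$,
\begin{equation}\label{F}
\begin{aligned}
F_1&=[V\cdot\nabla,\sD_i]\zeta_i-[\sD_i,\zeta_i]\dv V+[\sD_i,G]V_i+\zeta_i[\sD_i,G]B-[G,\zeta_i]\sD_iB,\\
F_2&=[V\cdot\nabla,\sD_i]V_i+\zeta_i[V\cdot\nabla,\sD_i]B+(\partial_iB-\zeta\cdot\partial_iV)\sD_iB\\
&\quad-\big(\sD_i(a\zeta_i)-a\sD_i\zeta_i-\zeta_i\sD_ia\big).
\end{aligned}
\end{equation}
The corresponding norm, which controls $\|u\|_{H^{N-1}}$, is
\[
Z=\|u\|_2+\|\zeta\|_{H^{N-1}}+\|(V,B)\|_{H^{N-1/2}} .
\]

\subsection{Waves of finite amplitude}

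\begin{lemm}\label{L:G}
On $\R^2$ or $\T$, let $r\ge3$ be an integer and $\|\zeta\|_{W^{r,\infty}}\le R$. The following hold with constants depending only on $r$ and $R$.

$(i)$ The operator $\cG=\Lambda^{-1}G\Lambda^{-1}$, and each of its derivatives with respect to $\zeta\in W^{r,\infty}$, is bounded on $H^s$ for $|s|\le r$.
Moreover $\int h\,Gh\approx\|\Lambda h\|_2^2$ and $\|(\cG-1)\Lambda h\|_2\les\|\zeta\|_\infty\|\Lambda h\|_2$.

$(ii)$ $\|h\|_{H^{3/2}}\les\|(G-\zeta\cdot\nabla)h\|_{H^{1/2}}+\|h\|_{H^{1/2}}$ and $\|[G,b]h\|_2\les\|b\|_{W^{4,\infty}}\|h\|_2$.
\end{lemm}

\begin{proof}
With $z=y-\eta(x)$, the Dirichlet integral becomes $\iint_{z<0}|\nabla\varphi-\zeta\partial_z\varphi|^2+(\partial_z\varphi)^2$.
This form is coercive and polynomial in $\zeta\in L^\infty$, so the Lax--Milgram theorem gives $(i)$ for $s=0$.
By translation invariance $[\partial_j,\cG]=\cG'[\partial_j\zeta]$. This gives $s=r$, and the other values follow by duality and interpolation.

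For a large constant $K$, the operators $K(1+|\zeta|^2)+G\pm\zeta\cdot\nabla$ are coercive on $H^{1/2}$. Using difference quotients and
interpolation, they are isomorphisms from $H^{s+1}$ to $H^s$ for $|s|\le1/2$. This proves the first bound in $(ii)$.
It also lets us write $h=(K+\cB)\psi$ with $\|\psi\|_{H^1}\les\|h\|_2$, and the second bound follows from~\eqref{shape} and $(i)$.
\end{proof}

\begin{prop}\label{P:large}
Set $N_1=N/2+20$ and consider a smooth solution of~\eqref{WW}--\eqref{law} on $[0,t_1]$.

$(i)$ If $\|u\|_{H^{10}}\le R$ and $L\ge L(R)$, then $a\ge c(R)>0$ and $a$, $D_ta$, $\nabla(V,B)$ are bounded by $C(R)$.

$(ii)$ If in addition $\|u\|_{H^{N_1}}\le R'$ on $[0,t_1]$, then $Z(t)\le Ce^{Ct}(1+Z(0))$ with $C=C(R,R')$.
\end{prop}

\begin{proof}
$(i)$ The upper bounds follow from Lemma~\ref{L:G}, \eqref{P1} and~\eqref{a}. In particular
$\Lambda P=(\Lambda\cP\Lambda)\cG\Lambda\psi$, so that $\|\cB P\|_\infty\les\sigma L^{1/2}$, which tends to $0$. For the lower bound we use the argument of Wu~\cite{W1}.
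The second bracket in~\eqref{a} is nonnegative because $|\nabla_{x,y}\phi|^2$ is subharmonic. The first is the trace of $-\partial_y(\tilde\eta-y)$.
The function $\tilde\eta-y$ is harmonic and positive, vanishes on the surface, and is at least $1$ for $y\le-\|\eta\|_\infty-1$.
Harnack's inequality and Hopf's lemma give $1-\cB\eta\ge c(R)$.

$(ii)$ By Lemma~\ref{L:G}, the functions $\eta,V,B,a-1$ are bounded in $H^{N/2+10}$. For $h$ bounded in this space, we claim that
\begin{equation}\label{comm}
\|[\partial^\alpha,G]h\|_{H^s}\les\|h\|_{H^{N-1}}+\|\eta\|_{H^N}\qquad(s=0,1,\quad|\alpha|\le N-1-s).
\end{equation}
Indeed, the commutator is a sum of terms $G^{(j)}[\partial^{\alpha_1}\eta,\dots,\partial^{\alpha_j}\eta]\partial^{\alpha_0}h$ with $|\alpha_0|<|\alpha|$.
If $|\alpha_i|\le N/2$ for all $i\ge1$, Lemma~\ref{L:G} applies directly. If, say, $|\alpha_1|>N/2$, we differentiate the first formula in~\eqref{shape}, with
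$b=\partial^{\alpha_1}\eta$, in the other directions. Lemma~\ref{L:G} then gives the bound $\|b\|_{H^{s+1}}$.

By~\eqref{P1}, $\|\Lambda P\|_{H^N}\les Z$. Applying $N-2$ derivatives to~\eqref{a} and using~\eqref{comm} with $s=1$, we find $\|a-1\|_{H^{N-3/2}}\les Z$.
The product rules, \eqref{comm} and Lemma~\ref{L:G}$(ii)$ now give $\|F_1\|_2+\|F_2\|_{H^{1/2}}\les Z$ in~\eqref{F}.
So the energy of~\eqref{top} satisfies $\frac d{dt}E^{1/2}\les Z$ and $E^{1/2}\les Z$. Finally,
\[
g=-(G-\zeta\cdot\nabla)\Delta^{N/2-1}B-[\Delta^{N/2-1},G]B,\qquad \dv V=-GB,\qquad\curl(V+B\zeta)=0 .
\]
By Lemma~\ref{L:G}$(ii)$ and~\eqref{comm}, these relations yield $Z\les1+E^{1/2}+\|(V,B)\|_{H^{N-1}}$. The last term is absorbed by interpolation,
and we conclude with Gronwall's lemma.
\end{proof}

\begin{prop}\label{P:local}
Smooth data with $\|u(0)\|_{H^{N-1}}\le R$ generate, for $L\ge L(R)$, a unique local smooth solution of~\eqref{WW}--\eqref{law}.
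It can be continued as long as $\|u\|_{H^{N-1}}\le R$.
\end{prop}

\begin{proof}
The coefficient~\eqref{a} is positive initially. A local $C^\infty$ solution on $\T$ is obtained from the Nash--Moser theorem~\cite{Ha}, as in
the construction of Lannes~\cite{La} for the undamped equations. That construction rests on tame estimates in $H^s\times H^{s+1/2}$ for
the linearized system~\eqref{model}, \eqref{lin}. The law~\eqref{law} adds the term $\cP(Gg-\dv(Vf))$ to its second equation.
Since $\cP$ has order $-3/2$, this term is a bounded operator from $H^s\times H^{s+1/2}$ to $H^{s+1/2}$, with tame bounds, and Gronwall's lemma absorbs it.
Uniqueness follows from~\eqref{dE2}, as in Step~2 of Section~\ref{S:proof}, and it implies $\Gamma$-invariance.
If $\|u\|_{H^{N-1}}\le R$ on a bounded interval $[0,t_*)$, Proposition~\ref{P:large}$(ii)$, applied with larger and larger values of $N$, bounds every
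Sobolev norm. Hence the solution can be restarted at $t_*$.
\end{proof}

\section{Strategy of the proof}\label{S:strategy}

Up to a time $T$, which is a small power of $L$, the waves are far from the beach. We compare them with the open-sea solution by means
of~\eqref{dE2}, which loses only a power of $T$. At time $T$ their energy is still large, but their amplitude is a negative power of $L$.
From then on we remove the quadratic terms and treat the equations as a perturbation of the damped linear system.

For $8\le p<\infty$, we measure the amplitude by
\[
m=\|u\|_{W^{10,p}},\qquad\text{and we set}\qquad\mu=m+\sigma .
\]
In this section the constants may depend on $p$, and $m_0=m_0(p)$ is a small positive number. No smallness of $Z$ is required.
The first estimate is an energy inequality without cubic terms. For the undamped equations such inequalities are due to
Wu~\cite{W2}, Alazard and Delort~\cite{AD}, Hunter, Ifrim and Tataru~\cite{HIT} and Zheng~\cite{Z}, among others. The idea of combining one with
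a Strichartz estimate on a large torus comes from~\cite{Z}.

\begin{prop}\label{P:energy}
Consider a smooth solution of~\eqref{WW}--\eqref{law} with $\mu\le m_0$. There is a function $\cE\approx Z^2$ such that
\[
\frac{d\cE}{dt}\le Cm\mu Z^2+C\sigma L^{-1}\|B\|_{H^{N-5/4}}^2 .
\]
Moreover $\|D_ta\|_\infty+\|\nabla(V,B)\|_\infty\les\|u\|_{W^{2,\infty}}+m\mu$, and $\|B\|_{H^{j-1}}\les\|u\|_{H^j}$ for integers $1\le j\le N$.
\end{prop}

The second is a normal form in the sense of Shatah~\cite{Sh} (see also~\cite{GMS}). What matters here is its interaction with the pressure.

\begin{prop}\label{P:nf}
Consider a solution with $\mu\le m_0$, in the basin or in the open sea (where $\sigma=0$ and $\cP=0$).
There is a function $v$, with mean zero in the basin, such that
\[
\partial_tv+i\Lambda v+i\Lambda\cP\Lambda\IM v=F,\qquad \|v-u\|_{W^{10,p}}\les m\|u\|_{W^{13,p}},
\]
and, for integers $1\le j\le N-5$,
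\[
\|v-u\|_{H^j}\les m\|u\|_{H^{j+4}},\quad
\|F\|_{H^j}\les m(m+\sigma L^{1/2})\|u\|_{H^{j+4}},\quad
\|\Lambda F\|_{H^{j-1}}\les m\mu\|u\|_{H^{j+4}} .
\]
\end{prop}

The third concerns the real-linear semigroup $S(t)$ of the equation $\partial_tv+i\Lambda v+i\Lambda\cP\Lambda\IM v=0$, acting on functions of mean zero on $\T$.
For $h\in L^1(\R^2)$, let $\Pi h=\sum_{\varsigma\in\Gamma}h\circ\varsigma$, and let $\Pi_0h$ be $\Pi h$ minus its mean. Set
\[
w(t)=\jp{t/L}^{-M},\qquad l=M+20 .
\]

\begin{prop}\label{P:linear}
$(i)$ For $s\ge0$ and integers $j\ge0$, one has $\|S(t)h\|_{H^s}\les A^C\jp{t/L}^{-j}\|h\|_{H^{s+j/2}}$.

$(ii)$ For $1\le\tau\le L$,
\begin{align*}
\|w^{-1}S(t)h\|_{L^2(0,\infty;W^{10,p})}&\les L^{2/p}\|\Lambda h\|_{H^l},\\
\|w^{-1}S(t)h\|_{L^2(\tau,\infty;W^{10,p})}&\les L^{2/p}\tau^{-1/4}\|h\|_{W^{l,1}} .
\end{align*}

$(iii)$ Let $h=\eta_1+i\Lambda\psi_1$, where $\eta_1,\psi_1$ are real functions on $\R^2$ supported in $|x|\le L^{1/2}$.
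For $\mathsf M=1$ or $\mathsf M=\nabla\Lambda^{-1}$, and all $t\ge0$,
\[
\big\|\mathsf MS(t)\Pi_0h-\mathsf Me^{-it\Lambda}h\big\|_{L^2(W_L)}\les L^{-1/2}\|(\eta_1,\psi_1)\|_{W^{5,1}} .
\]
\end{prop}

\section{Proof of Theorem~\ref{T:main}}\label{S:proof}

In this section constants may depend on $C_0$. We set $T=L^\beta$, where $\beta>0$ is small and will be fixed in Step~2.
Let $\vartheta$ be a smooth radial cut-off with values in $[0,1]$, equal to $1$ for $|x|\le1/2$ and to $0$ for $|x|\ge1$, and let $\vartheta_\rho=\vartheta(\cdot/\rho)$.

\step{Step 1: moving the open-sea solution into the basin.}
We first compare the two Dirichlet to Neumann operators.

\begin{lemm}\label{L:transplant}
Let $\eta,\psi\in H^5(\R^2)$ be supported in $|x|\le\rho=L^{1/2}$, with $\|\eta\|_{W^{2,\infty}}\les1$. Then
\[
\big\|G(\Pi\eta)\Pi\psi-\Pi\big(\vartheta_{L/2}\,G(\eta)\psi\big)\big\|_{L^2(\T)}\les L^{-1/2}\|\psi\|_\infty .
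\]
\end{lemm}

\begin{proof}
Assume $\|\psi\|_\infty=1$. Let $\phi$ and $\phi^{\rm per}$ be the planar and the periodic potentials, and write $X=(x,y)$.
The maximum principle gives $|\phi|\le4\rho/|X-2\rho e_3|$. For $|x|>\rho$ the surface is flat and $\phi$ vanishes on it, so $\phi$ extends by odd reflection.
Hence $|\phi|+L|\nabla_X\phi|\les L^{-1/2}$ for $L/4\le|X|\le L/2$. The bounded function $\Phi=\phi^{\rm per}-\Pi(\vartheta_{L/2}(X)\phi)$ vanishes on the surface and
satisfies $|\Delta_X\Phi|\les L^{-5/2}1_{y>-L}$. Comparing it with a function of $y$ alone, we find $|\Phi|\les L^{-3/2}\jp y$. The boundary gradient estimate gives
$|\nabla_X\Phi|\les L^{-3/2}$ on the surface, and the lemma follows since $\T$ has area $16L^2$.
\end{proof}

Write $U^\infty=(\eta^\infty,\psi^\infty)$. The Stein--Weiss inequality $\|\jp x^{1/4}\Lambda^{-1}h\|_2\les\|\jp x^{3/4}h\|_2$ (see~\cite{SW}) gives
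$\|\jp x^{1/4}U^\infty\|_2+\|U^\infty\|_{H^N}\les\jp t^2$. Since $N_1+1\le2N/3$, interpolation yields
\begin{equation}\label{tail}
\|(1-\vartheta_\rho)U^\infty(t)\|_{H^{N_1+1}}\les\jp t^2\rho^{-1/12}\qquad(\rho\ge1).
\end{equation}
By the Gagliardo--Nirenberg inequality we also have
\begin{equation}\label{decay}
\|u^\infty(t)\|_{W^{11,8}}\les\|u^\infty(t)\|_\infty^{3/4}\|u^\infty(t)\|_{H^{44}}^{1/4}\les\jp t^{-2/3}.
\end{equation}

Take $\rho=L^{1/2}$, set $U^{\rm a}=\Pi(\vartheta_\rho U^\infty)$, and let $u^{\rm a}$ be the associated complex function.
We claim that, for $\beta$ small and $t\le T$, $U^{\rm a}$ solves~\eqref{WW} on $\T$, with $P=0$, up to a residual $R$ such that
\begin{equation}\label{app}
\|R\|_{H^{1/2}}+\|u^{\rm a}-u^\infty\|_{H^{N_1}(Q_L)}\les L^{-1/60},\qquad\|u^{\rm a}\|_{H^{N-1}}\les T^2 .
\end{equation}
By Lemmas~\ref{L:transplant} and~\ref{L:G} and by~\eqref{tail}, $G(\eta^{\rm a})\psi^{\rm a}=\Pi(\vartheta_{L/2}\partial_t\eta^\infty)+O(T^CL^{-1/24})$ in $L^2$.
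Next, $\|(1-\vartheta_\rho)\eta^\infty\|_2\les T^2/\rho$ and $\|\partial_t^2\eta^\infty\|_2\les T^C$. Interpolating in time on $[t,t+1]$, we get
$\|(1-\vartheta_\rho)\partial_t\eta^\infty\|_2\les T^CL^{-1/4}$. So the first equation holds up to $O(T^CL^{-1/24})$ in $L^2$.
The same is true of the second, whose nonlinear term is a pointwise function of $\nabla\eta$, $\nabla\psi$ and $G\psi$.
Since $\|R\|_{H^1}\les T^C$, we obtain $\|R\|_{H^{1/2}}\les T^CL^{-1/48}$.
The bounds for $u^{\rm a}$ follow from~\eqref{tail}, because $\Lambda(\vartheta_\rho\psi^\infty)$ and its derivatives are $O(\rho T^2|x|^{-5/2})$ for $|x|\ge2\rho$.

\step{Step 2: the interval $0\le t\le T$.}
Take $p=8$. Let $U=(\eta,\psi)$ be the solution in the basin, and set $\dot U=U^{\rm a}-U$ and $\dot u=u^{\rm a}-u$. We work on an interval $[0,t_*]\subset[0,T]$ on which
\begin{equation}\label{boot1}
\|\dot u\|_{H^{N_1}}\le1/T .
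\end{equation}
By~\eqref{tail} this holds strictly at $t=0$. From~\eqref{decay} and~\eqref{app} we get
\begin{equation}\label{early}
\|u\|_{W^{2,\infty}}\les\jp t^{-1},\qquad\|u\|_{W^{11,8}}\les\jp t^{-2/3},\qquad\|u\|_{H^{N_1}}\les\jp t^{1/100}.
\end{equation}
Hence $\mu\le m_0$ after a time $t_0$ independent of $L$ and $\beta$. We use Proposition~\ref{P:large} before $t_0$ and Proposition~\ref{P:energy} after $t_0$.
Since $Z(0)\les1$ and $\sigma T\le1$, this gives
\[
Z\les1,\qquad a\approx1,\qquad\|D_ta\|_\infty+\|\nabla(V,B)\|_\infty\les\jp t^{-1}.
\]

The difference $\dot U$ solves the system linearized at $U$. The source term is $R+(0,P)$ plus a Taylor remainder.
Let $e=E^{1/2}$ be computed from~\eqref{lin}, so that $\|\dot u\|_{H^{-1/2}}\les e$. We have $\|\Lambda P\|_2\les\sigma L^{1/2}$. By Lemma~\ref{L:G}, the $H^1$ norm of the
Taylor remainder is at most a constant times
\[
\|\dot u\|_{H^6}^2\le\|\dot u\|_{H^{-1/2}}\|\dot u\|_{H^{13}}\les e/T .
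\]
Therefore~\eqref{dE2} gives $e'\le C_1\jp t^{-1}e+CL^{-1/60}$, with $C_1$ independent of $\beta$. Thus $e\les T^{C_1+1}L^{-1/60}$. Interpolating with the $H^{N-1}$ bound,
\[
\|\dot u\|_{H^{N_1}}\les T^2\big(T^{C_1+1}L^{-1/60}\big)^{1/3}.
\]
We fix $\beta$ so small that the right-hand side is at most $T^{-2}$. This improves~\eqref{boot1} for large $L$. By Proposition~\ref{P:local}, the solution exists on $[0,T]$ and satisfies all
the above bounds. In particular \eqref{main1}--\eqref{main3} hold for $t\le T$.

\step{Step 3: global existence and decay.}
Set $T_1=T^{1/200}$, and fix $p\ge8$, depending only on $\beta$, such that $L^{2/p}\le T_1^{1/10}$. By~\eqref{early} and the Sobolev embedding,
$m\les t^{-2/3}$ on $[T_1,T]$. Let $v$ be given by Proposition~\ref{P:nf}. We shall write Duhamel's formula starting from $T_1$.
Set $(\eta_1,\psi_1)=\vartheta_{\rho_1}U^\infty(T_1)$ with $\rho_1=T_1^{36}\le L^{1/2}$, and $h=\eta_1+i\Lambda\psi_1$. By~\eqref{tail} and~\eqref{boot1},
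\begin{equation}\label{h}
\|v(T_1)-\Pi_0h\|_{H^{l+1}}+\|u^\infty(T_1)-h\|_{H^1}\les T_1^{-2/3},\qquad\|(\eta_1,\psi_1)\|_{W^{l+1,1}}\les T_1^{38}.
\end{equation}

Let $K$ be a large constant, and consider an interval $[T,t_*]$ on which
\begin{equation}\label{boot2}
Z\le K,\qquad \|m/w\|_{L^2(T,t_*)}\le T_1^{-1/5}.
\end{equation}
Implicit constants may now depend on $K$. The function $m$ is Lipschitz in time, so $m(t)^3\les m(T)^3+\int_T^tm^2$, and $m\les T_1^{-2/15}$ on $[T_1,t_*]$.
In particular $\mu\le m_0$. By interpolation $\|u\|_{W^{13,p}}$ is small too, so that $m\le2\|v\|_{W^{10,p}}$. We also have
\begin{equation}\label{int}
\|m/w\|_{L^2(T_1,t_*)}\les T_1^{-1/6},\qquad\|w\|_{L^2(0,\infty)}\les L^{1/2},\qquad\int_{T_1}^{t_*}m\mu\,dt\les T_1^{-1/3}.
\end{equation}

\emph{Decay.} Let $s=N-5-M/2$. We use Proposition~\ref{P:linear}$(i)$ with $j=M$, the inequality
$w(t-t')w(t')\les w(t)\big(w(t')+w(t-t')\big)$, and~\eqref{int}. This gives
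\[
\|v(t)\|_{H^s}\les A^Cw(t)+A^C\int_{T_1}^tw(t-t')\,m\,(m+\sigma L^{1/2})\,dt'\les A^{C+1}w(t).
\]
Since $\|u-v\|_{H^s}\les m\les\|v\|_{H^s}$, we conclude, with a new $C$, that
\begin{equation}\label{Hs}
\|u(t)\|_{H^s}\les A^Cw(t).
\end{equation}

\emph{Amplitude.} As $l+5\le s$, Proposition~\ref{P:nf} and~\eqref{Hs} give $\|\Lambda F\|_{H^l}\les A^Cw\,m\mu$. We use Proposition~\ref{P:linear}$(ii)$, with $\tau=T/2$ for the term $\Pi_0h$,
together with Minkowski's inequality and $w(t-t')w(t')\les w(t)$. By~\eqref{h} and~\eqref{int},
\[
\|m/w\|_{L^2(T,t_*)}\les L^{2/p}\Big(T^{-1/4}T_1^{38}+T_1^{-2/3}+A^CT_1^{-1/3}\Big)\les A^CT_1^{-7/30}.
\]
This is $o(T_1^{-1/5})$ as $L\to\infty$.

\emph{Top norm.} Interpolating between $\|B\|_{H^{s-1}}\les A^Cw$ and $\|B\|_{H^{N-1/2}}\le K$, we get
\[
\|B\|_{H^{N-5/4}}^2\les A^C\jp{t/L}^{-3M/(11+M)} .
\]
We have $3M/(11+M)>1$ because $M\ge6$. So Proposition~\ref{P:energy} gives
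$\cE(t)\le\cE(T)+C(K)\big(T_1^{-1/3}+A^C/L\big)$. Since $\cE(T)$ is bounded independently of $K$, we obtain $Z\le K/2$ by choosing first $K$ and then $L_0$.

Both bounds in~\eqref{boot2} have been improved. Hence the solution is global and~\eqref{main1} holds. The estimate~\eqref{main2} follows from~\eqref{Hs}.

\step{Step 4: comparison for $t\ge T$.}
By Proposition~\ref{P:nf} and~\eqref{int}, $\int_{T_1}^\infty\|F\|_{H^1}dt\les AT_1^{-1/6}$ and $\|u-v\|_{H^1}\les T_1^{-2/15}$.
Using~\eqref{h} and Proposition~\ref{P:linear}$(i)$ with $j=0$, we find
\[
\|u(t)-S(t-T_1)\Pi_0h\|_{H^1}\les A^CT_1^{-2/15}.
\]
In the open sea, Proposition~\ref{P:nf} and~\eqref{decay} give a source term of size $t^{-4/3+1/100}$ in $H^1$. In the same way,
\[
\|u^\infty(t)-e^{-i(t-T_1)\Lambda}h\|_{H^1}\les T_1^{-1/4}.
\]
Now $\eta$ is the real part of $u$ and $\nabla\psi$ is the imaginary part of $\nabla\Lambda^{-1}u$. By Proposition~\ref{P:linear}$(iii)$, the left-hand side of~\eqref{main3} is
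$O(A^CT_1^{-2/15}+L^{-1/2}T_1^{38})$. This proves the theorem with $\gamma=\beta/2000$.\qed

\section{Proof of Propositions~\ref{P:energy} and~\ref{P:nf}}\label{S:small}

We assume throughout this section that $\mu\le m_0$.

\subsection{Expansion of the Dirichlet to Neumann operator}
Set $Y^q=L^q$ for $q<\infty$ and $Y^\infty=W^{1,p}$.

\begin{lemm}\label{L:series}
On $\R^2$ and on $\T$, one has $G(\eta)=\sum_{j\ge0}G_j(\eta,\dots,\eta)$, where the $G_j$ are multilinear and translation invariant,
$G_0=|D|$, $G_1(b)=-[|D|,b]|D|-\nabla b\cdot\nabla$, and
\[
\|G_j(\eta_1,\dots,\eta_j)\eta_0\|_{Y^q}\le C^{j+1}\prod_{i=0}^j\|\nabla\eta_i\|_{Y^{q_i}}\qquad\text{if}\quad\frac1q=\sum_{i=0}^j\frac1{q_i}\le\frac12 .
\]
The constant depends only on $p$ and on the largest finite $q_i$.
\end{lemm}

\begin{proof}
Extend $\nabla_{x,y}\phi$ by zero above the surface. Its divergence and curl are carried by the surface, with densities $-G\psi$ and $-\omega$, where
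$\omega=(\nabla^\perp\psi,\zeta\cdot\nabla^\perp\psi)$. With $X=(x,\eta(x))$, the normal component of the Biot--Savart formula reads
\[
G\psi(x)=\frac{(\zeta(x),-1)}{2\pi}\cdot\mathrm{p.v.}\!\int_{\R^2}\frac{G\psi(x')\,(X-X')+\omega(x')\times(X-X')}{|X-X'|^3}\,dx'.
\]
In the periodic case we insert $\vartheta_R$ and let $R\to\infty$. The operator acting on $G\psi$ on the right vanishes when $\eta=0$.
We expand the kernel in powers of $(\eta(x)-\eta(x'))/|x-x'|$ and solve for $G\psi$ by a Neumann series.
Then $G_j$ is a combination, with total weight at most $C^j$, of compositions of multiplications by $\nabla\eta_i$ and of operators
\[
h\mapsto\mathrm{p.v.}\!\int\frac{(x-x')^\alpha}{|x-x'|^{2+|\alpha|}}\prod_{i=1}^n\frac{\eta_i(x)-\eta_i(x')}{|x-x'|}\,h(x')\,dx',\qquad|\alpha|\le1,\quad n+|\alpha|\text{ odd}.
\]
Writing each difference as an average of $\nabla\eta_i$ over $[x',x]$, we get a sum of $2^n$ Christ--Journ\'e commutators, with odd Calder\'on--Zygmund kernels whose constants
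are polynomial in $n$. By the theorem of Seeger, Smart and Street~\cite{SSS}, such a commutator is bounded from $L^{q_0}\times\dots\times L^{q_n}$ to $L^q(\R^2)$ whenever
$1/q=\sum1/q_i\in(0,1)$, the values $q_i=\infty$ being allowed, and its norm is at most $C(q)$ times a fixed power of $n+1$.

These bounds pass to $\T$. For $n=0$ the operator is a Riesz transform. For $n\ge1$ and periodic $\eta_i$ the kernel is integrable at infinity; we apply the planar bound to
$\vartheta_R\eta_i$ and $\vartheta_Rh$, divide by $R^{2/q}$, and let $R\to\infty$. Finally, the Leibniz rule gives the bound in $W^{1,p}$ when all the arguments are in $W^{1,p}\subset L^\infty$.
Each elementary operator therefore satisfies the estimate of the lemma, and this estimate is stable under composition. The formula for $G_1$ is~\eqref{shape} at $\eta=0$.
\end{proof}

Suppose that $s\le N$ derivatives are distributed among the arguments of $G_j$, and that the $i$-th receives $s_i$ of them. We take $q_i=qs/s_i$ and use
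$\|\nabla^{s_i}h\|_{q_i}\les\|h\|_\infty^{1-s_i/s}\|h\|_{W^{s,q}}^{s_i/s}$. Thus the $G_j$ obey the same tame estimates as products. In particular, for $q\in\{2,p\}$,
\begin{equation}\label{G1}
\|(G-|D|)h\|_{W^{s,q}}\les m\|\nabla h\|_{W^{s,q}}+\|\zeta\|_{W^{s,q}}\|\nabla h\|_{W^{1,p}},
\end{equation}
and $G-|D|-G_1(\eta)$ satisfies the same bound with one more factor $m$. We also have
\begin{gather}
\|(G-|D|)h\|_{H^{N-3/2}}\les m\|\nabla h\|_{H^{N-3/2}}+\|\zeta\|_{H^{N-1}}\|\nabla h\|_{W^{1,p}},\label{G2}\\
\|[G,b]h\|_2\les\|\nabla b\|_{W^{1,p}}\|h\|_2,\qquad\|[G-|D|,b]h\|_2\les m\|\nabla b\|_{W^{1,p}}\|h\|_2 .\label{G3}
\end{gather}
To prove~\eqref{G2}, commute $N-2$ derivatives and estimate the commutator in $H^1$ as above. For the main term, interpolate between the bounds
$\|(G-|D|)h\|_{H^s}\les m\|\nabla h\|_{H^s}$, $s=0,1$. The estimates~\eqref{G1} and~\eqref{G2} also hold for $\cB-|D|$.

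To prove~\eqref{G3}, let $\bar h$ be the mean of $h$ and $\varphi=|D|^{-1}h$. Then $h=\cB\varphi+\bar h+h'$ with $\|h'\|_2\les m\|h\|_2$, and by~\eqref{shape}
\[
[G,b]h=-G'[b]\varphi-\nabla b\cdot(\nabla\varphi-\zeta\cB\varphi)+\bar h\,Gb+[G,b]h'.
\]
Absorbing the last term gives the first bound. Subtracting the same identity for $\eta=0$ gives the second.

\subsection{Linear approximations}
We split $\partial_t\eta=\Lambda(\Lambda\psi)+(G-|D|)\psi$ and use~\eqref{P1}, \eqref{G1} and $\sigma L^{1/2}\le1$. This gives
\begin{equation}\label{P3}
\|\nabla P\|_{W^{9,p}}\les m\mu,\qquad\|\nabla P\|_{H^j}\les\mu\|u\|_{H^{j+1}},\qquad\||D|^{3/2}P\|_{H^{N-1}}\les\sigma Z,
\end{equation}
where for the last bound we used $\partial_t\eta=B-V\cdot\zeta$. It follows that $\nabla\partial_t\psi=-\zeta+O(m\mu)$ and $\partial_t^2\eta=-|D|\eta+O(m\mu)$ in $W^{8,p}$.
By the same splitting, $\|\nabla\partial_tP\|_{W^{8,p}}\les m\mu$. Using~\eqref{a} and its time derivative, we find that, up to $O(m\mu)$ in $W^{5,p}$,
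\begin{equation}\label{low}
B\equiv|D|\psi,\quad V\equiv\nabla\psi,\quad a-1\equiv-|D|\eta,\quad D_ta\equiv\dv V,\quad\Lambda(\partial_t+i\Lambda)u\equiv0 .
\end{equation}
All but the fourth of these will also be used in $L^2$, where the error is $O(\mu Z)$. The last two assertions of Proposition~\ref{P:energy} follow from~\eqref{low} and~\eqref{G1}.

\subsection{Multipliers}
Consider a symbol defined for three frequencies with sum zero, and a dyadic region where their lengths $k_i$ are comparable to $\lambda_i$.
Write $\nu=\min\lambda_i$ and $\lambda=\max\lambda_i$. We say that the symbol has \emph{size} $\varpi$ if, after division by $\varpi$, it is bounded in $C^\infty$ as a function of
$(\xi_{\min}/\nu,\xi_{\max}/\lambda)$, uniformly in the region. For example, $k_i$ has size $\lambda_i$, and the difference of two lengths has the size of the third.
By Fourier inversion, a dyadic piece of the corresponding trilinear form is $\varpi$ times an average, with a rapidly decreasing weight, of integrals
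\begin{equation}\label{tensor}
\int J_1h_1\,J_2h_2\,J_3h_3\,dx .
\end{equation}
Here $J_i$ is a Littlewood--Paley operator at frequency $\lambda_i$ followed by a translation by $x_i/\lambda_i$, and the average is taken over the $x_i$.

\subsection{Proof of Proposition~\ref{P:nf}}
Let $k_1,k_2$ be the lengths of the input frequencies, $k_0$ that of the output, and $d_i=k_0+k_1+k_2-2k_i$. The quadratic terms of $\partial_t\eta$ and $\partial_t\psi$ are bilinear in
$(\eta,\psi)$ and $(\psi,\psi)$, with symbols $-d_0d_2/2$ and $d_1d_2/4$. Define
\[
\mathsf c=\frac{d_0d_1(d_0+d_1)-d_2(d_0^2+d_1^2)}{2(d_0d_1+d_0d_2+d_1d_2)},\qquad
\mathsf a=\frac{\mathsf c+\mathsf c^*}2,\qquad\mathsf b=-\frac{d_1d_2}4-\frac{k_1\mathsf c+k_2\mathsf c^*}2,
\]
where $\mathsf c^*$ is obtained by exchanging the indices $1$ and $2$. We use the same letters for the bilinear operators, discarding zero frequencies on $\T$, and set
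\[
\eta^\sharp=\eta+\mathsf a(\eta,\eta)+\mathsf b(\psi,\psi),\qquad\psi^\sharp=\psi+\mathsf c(\eta,\psi),\qquad v=\eta^\sharp+i\Lambda\psi^\sharp .
\]
When $P=0$, the quadratic terms of $\partial_t\psi^\sharp+\eta^\sharp$ cancel by the definition of $\mathsf a$ and $\mathsf b$. Those of $\partial_t\eta^\sharp-|D|\psi^\sharp$ cancel because
$d_0\mathsf c+(d_0+d_1)\mathsf c^*=d_2(d_0-d_1)/2$.

Each $d_i$ has size $\min_{j\ne i}\lambda_j$. So the products $d_id_j$, $i\ne j$, have size $\nu\lambda$. Their sum equals $\sum k_id_i$, which is bounded below by a multiple of $\nu\lambda$.
Hence $\mathsf c$ has size $\lambda_2$, $\mathsf a$ has size $\lambda$, and $\mathsf b$ has size $\lambda_1\lambda_2$. Thus $\psi$ enters only through its gradient:
\[
v=u+\mathsf T(\mathsf y,\mathsf y),\qquad \mathsf y=(\eta,\nabla\psi),
\]
where $\mathsf T$ is symmetric and has size $\jp\lambda$. In~\eqref{tensor} we apply Bernstein's inequality to the factor of lowest frequency. This yields a factor $\nu^{2/p}$, which makes the sum over
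low frequencies converge. For $q\in\{2,p\}$ we obtain
\[
\|\mathsf T(\mathsf y,\mathsf y')\|_{W^{j,q}}\les\|\mathsf y\|_p\|\mathsf y'\|_{W^{j+2,q}}+\|\mathsf y\|_{W^{j+2,q}}\|\mathsf y'\|_p .
\]
The bounds for $v-u$ follow. The equation for $v$ holds with
\[
F=F^{(3)}+2\mathsf T(\mathsf y,\mathsf y')-i\Lambda\cP\Lambda H,\qquad \mathsf y'=\partial_t\mathsf y-(|D|\psi,-\zeta),\qquad H=(\cG-1)\Lambda\psi-\IM(v-u),
\]
where $F^{(3)}$ collects the terms of degree at least three in the undamped equation for $u$. By~\eqref{G1} and~\eqref{P3}, $\|\mathsf y'\|_p\les m\mu$ and
$\|\mathsf y'\|_{H^{j+2}}\les\mu\|u\|_{H^{j+4}}$. So the first two terms of $F$ are $O(m\mu\|u\|_{H^{j+4}})$ in $H^j$.
By Lemma~\ref{L:G}$(i)$ and~\eqref{G1}, $\|H\|_{H^j}\les m\|u\|_{H^{j+4}}$. We conclude with~\eqref{P1}, taking $(\alpha,\beta)=(\frac12,\frac12)$ and $(1,\frac12)$.\qed

\subsection{Proof of Proposition~\ref{P:energy}}
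Let $f,g$ be given by~\eqref{top}, and set $z=f+i\Lambda g$ and $E=E(f,g)$.

\step{Step 1: the highest derivatives.}
We apply~\eqref{G2} to the relations $GB=-\dv V$ and~\eqref{a}, and use $\curl(V+B\zeta)=0$. In $L^2$ we get
\begin{equation}\label{high}
\begin{gathered}
|D|^{N-1/2}B=\Lambda g+O(mZ),\qquad|D|^{N-1/2}V=\nabla|D|^{-1}\Lambda g+O(mZ),\\
|D|^{N-3/2}(a-1+|D|\eta)=O(\mu Z).
\end{gathered}
\end{equation}
Since $\|(V,B)\|_2\les\|\nabla\psi\|_2$ and $\nabla\psi=V+B\zeta$, interpolation gives $\cH+E\approx Z^2$.

Consider the pressure term in~\eqref{dE}. Let $B^\circ$ be $B$ minus its mean, so that $\partial_t\eta=B^\circ+O(mZ)$ in $H^{N-1}$.
By~\eqref{P1}, \eqref{high} and~\eqref{P2},
\begin{align*}
-2\int|D|^NP\,Gg\,dx&=-2\int B^\circ|D|^{2N}\cP B^\circ dx+O(\sigma mZ^2)\\
&\le C\sigma L^{-1}\|B\|_{H^{N-5/4}}^2+Cm\mu Z^2 .
\end{align*}
As $\cH$ is nonincreasing, it remains to show that the other terms in~\eqref{dE} are, up to $O(m\mu Z^2)$, the time derivative of a quantity of size $O(mZ^2)$.

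\step{Step 2: the cubic terms.}
Let $\mathsf Q_1,\mathsf Q_2$ be the parts of~\eqref{F} which are bilinear in $(\zeta,V,B)$, after $a-1$ is replaced by $-|D|\eta$.
By the tame estimates, \eqref{G3}, \eqref{low} and~\eqref{high}, the pair $(\mathsf Q_1,\mathsf Q_2)$ is $O(mZ)$ in $L^2\times H^{1/2}$, and it differs from $(F_1,F_2)$ by $O(m\mu Z)$. Next, compare
\[
\cS=G'[\partial_t\eta]+V\cdot[\nabla,G]+[V,G]\cdot\nabla+(\dv V)G\quad\text{and}\quad
\cS_1=G_1(B)+[V,|D|]\cdot\nabla+(\dv V)|D| .
\]
By Lemma~\ref{L:series} and~\eqref{G3}, $\cS_1=O(m)$ and $\cS-\cS_1=O(m^2)$ as operators from $\dot H^1$ to $L^2$. Both are symmetric, so the same bounds hold from $\dot H^{1/2}$ to $\dot H^{-1/2}$.
With $g_0=|D|^{N-1}B$, the remaining terms in~\eqref{dE} are therefore equal, up to $O(m\mu Z^2)$, to
\[
\mathsf C=\int\Big(2(\dv V)f^2+g_0\,\cS_1g_0+2f\,\mathsf Q_1+2\mathsf Q_2\,|D|g_0\Big)dx .
\]

We regard $\mathsf C$ as a sum of trilinear forms in $\eta$, $\Lambda^{-1}V$ and $\Lambda^{-1}B$. The symbols of $G_1(h_1)h_2$ and $[|D|,h_1]h_2$ have sizes $\lambda_1\lambda_2$ and $\lambda_1$.
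With this count, every factor $\zeta$, $V$ or $B$ in $\mathsf C$ carries at least one derivative. So each symbol has a size $\prod\lambda_i^{n_i}$ with $n_i\ge3/2$ and $\sum n_i=2N+3/2$.
In particular it has size $\nu^{3/2}\lambda^{2N}$.

We decompose $\mathsf C$ dyadically. By~\eqref{low}, the factor of lowest frequency may be replaced by its linear expression in $u,\bar u$. If $\lambda>1$, by~\eqref{high} the other two factors may be replaced by
their linear expressions in $|D|^{-N}z$ and $|D|^{-N}\bar z$. If $\lambda\le1$ we express them in terms of $u,\bar u$. By~\eqref{tensor} and the Cauchy--Schwarz inequality in $\lambda$, the total error is $O(m\mu Z^2)$.

\step{Step 3: the corrector.}
By the flat flow we mean $\partial_tu=-i\Lambda u$, $\partial_tz=-i\Lambda z$. Along this flow the symbols are multiplied by $i\Phi$, where $\Phi=\pm k_1^{1/2}\pm k_2^{1/2}\pm k_3^{1/2}$.
If $0<x\le x'$ then $\sqrt x+\sqrt{x'}-\sqrt{x+x'}\ge\frac12\sqrt x$. Hence $1/\Phi$ has size $\nu^{-1/2}$. It has size $\lambda^{-1/2}$ if the two highest frequencies carry the same sign.
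Dividing the symbols by $i\Phi$, we obtain a form $I$ whose derivative along the flat flow is the form found in Step~2.

For $\lambda\le1$, $I$ is cubic in $u,\bar u$, with size $\nu\lambda^{2N}$. By the last relation in~\eqref{low}, its true derivative differs from the flat one by $O(m\mu Z^2)$.

For $\lambda>1$, the terms in $zz$ and $\bar z\bar z$ have size $\nu^{3/2}\lambda^{-1/2}$, and the terms in $z\bar z$ have size $\nu$. In the latter, let $k_2,k_3$ be the lengths of the frequencies of $z$ and $\bar z$.
We expand $z=f+i\Lambda g$ and replace $k_2^{1/2}$ by $k_3^{1/2}$. The error has size $\nu^2/\lambda\le\nu^{3/2}\lambda^{-1/2}$. By~\eqref{tensor}, this part of $I$ is a sum over $\nu$ and $\lambda$ of averages of
\[
I_1=\int b\,(f'f''+g'|D|g''),\qquad I_2=\lambda^{1/2}\int b\,(f'g''-g'f''),\qquad I_3=\lambda^{-1/2}\int b\,h'h''.
\]
Here $(f',g')=J_2(f,g)$, $(f'',g'')=J_3(f,g)$, $h'\in\{f',\lambda^{1/2}g'\}$, $h''\in\{f'',\lambda^{1/2}g''\}$, and $b$ is $\nu$ or $\nu^{3/2}$ times $J_1u$ or $J_1\bar u$.
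Let $\dot b$ be the flat derivative of $b$. By~\eqref{low},
\begin{equation}\label{b}
\sum_\nu\big(\|b\|_{W^{2,p}}+\|\dot b\|_\infty\big)\les m,\qquad\sum_\nu\|D_tb-\dot b\|_\infty\les m\mu .
\end{equation}
To avoid a loss of half a derivative, we replace $I_1$ by
\[
\tilde I_1=\int b\,(af'f''+g'Gg'').
\]
Let $\tilde I$ be the real part of the resulting corrector, including the terms with $\lambda\le1$. Then $|\tilde I|\les mZ^2$, and we set $\cE=\cH+E-\tilde I$.

\step{Step 4: the derivative of the corrector.}
Let $J=J_2$ or $J_3$. Then
\[
D_tJf=GJg+r_1,\qquad D_tJg=-aJf+r_2,
\]
with $r_1=JF_1+[J,G]g+[V\cdot\nabla,J]f$ and $r_2=J(F_2-|D|^NP)-[J,a]f+[V\cdot\nabla,J]g$. We claim that
\begin{equation}\label{r}
\|Jf\|_2+\|Jg\|_{H^{1/2}}\le c_\lambda Z,\qquad\|r_1\|_2+\|r_2\|_{H^{1/2}}\le c_\lambda\mu Z,
\end{equation}
where $\sum_{\lambda>1}c_\lambda^2$ is bounded by a polynomial in the translation parameter of $J$. The commutators with $V\cdot\nabla$ and $a$ are classical~\cite[\S2.10]{BCD}.
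For the remaining one, $J$ is an average of translations of length about $1/\lambda$, and $[\nabla,G]=O(m)$ from $H^1$ to $L^2$.
Hence $[J,G]=O(m/\lambda)$ from $H^1$ to $L^2$ and, by duality, from $L^2$ to $H^{-1}$. If $J_0$ is a cut-off to frequencies $\les\lambda$ with $J_0J=J$, then
$[J,G]=[J,G]J_0+J_0[J,G](1-J_0)$, so $[J,G]=O(m)$ on $L^2$. By interpolation $\|[J,G]g\|_2\les m\lambda^{-1/2}Z$, and~\eqref{r} follows.

Recall that $\frac d{dt}\int h=\int(D_th+h\dv V)$. Since $G$ is symmetric, the terms of highest order combine into commutators:
\begin{align*}
\frac{d\tilde I_1}{dt}&=\int D_tb\,(af'f''+g'Gg'')-\int af''\,[G,b]g'+\cdots,\\
\frac{dI_2}{dt}&=\lambda^{1/2}\int D_tb\,(f'g''-g'f'')-\lambda^{1/2}\int g''\,[G,b]g'+\cdots .
\end{align*}
The omitted terms contain $r_1$, $r_2$, $\dv V$, $D_ta$ or $[D_t,G]$. By~\eqref{r} they are $O(\|b\|_{W^{1,\infty}}\mu c_\lambda^2Z^2)$.
The displayed terms become the flat derivatives of $I_1$ and $I_2$ when $a,G,D_tb$ are replaced by $1,|D|,\dot b$. By~\eqref{G3} and~\eqref{b}, this replacement costs $O(m\mu c_\lambda^2Z^2)$ after summation in $\nu$.
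For $I_3$, the functions $D_th'$ and $D_th''$ differ from their flat values by $O(\lambda^{1/2}\mu c_\lambda Z)$ in $L^2$, and the factor $\lambda^{-1/2}$ compensates for the loss.
Summing over $\lambda$ and averaging, we get $d\tilde I/dt=\mathsf C+O(m\mu Z^2)$. The proposition is proved.\qed

\appendix

\section{Uniform estimates for the linearized problem}\label{S:linear}

We prove Proposition~\ref{P:linear}. Dividing lengths by $L$ and times by $L^{1/2}$ brings us to the torus $(\R/4\mathbb Z)^2$. There, with $v=\eta+iq$, the equation reads
\[
\partial_t\begin{pmatrix}\eta\\q\end{pmatrix}=\cA\begin{pmatrix}\eta\\q\end{pmatrix},\qquad
\cA=\begin{pmatrix}0&\Lambda\\-\Lambda&-A\,\cC^*\cC\end{pmatrix},\qquad\cC=\jp D^{-3/4}\chi_0\Lambda .
\]
The operator $\cA$ generates a contraction semigroup $S_1(t)$ on the functions of mean zero in $L^2$. A frequency $\lambda$ becomes $\ell=\lambda L$.

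\step{Step 1: decay.}
Let $\omega\ge0$, and let $h$ have mean zero and spectrum in $\big||\xi|-\omega\big|\le1/4$. We claim that
\begin{equation}\label{obs}
\|h\|_2\les\jp\omega^{1/4}\|\cC h\|_2 .
\end{equation}
For bounded $\omega$ this holds because $\cC$ is injective on trigonometric polynomials of mean zero. Let $\omega$ be large. For each $\xi_2$ with $|\xi_2|\le4\omega/5$, the spectrum contains
at most two points $(\pm\xi_1,\xi_2)$, and $|\xi_1|\ge\omega/2$. Since $\chi_0=1$ on a strip around the line $x_1=1$, Parseval's identity in $x_2$ shows that $\|\chi_0h\|_2$ controls these modes.
The strip around $x_2=1$ controls the others. As $\cC h=\omega^{-1/4}\chi_0h+O(\omega^{-5/4}\|h\|_2)$, the claim follows.

Now let $(i\tau-\cA)U=F$, with $\tau\in\R$ and $U=(\eta,q)$. Then $A\|\cC q\|_2^2\le\|F\|_2\|U\|_2$ and
\[
(|D|-\tau^2)q=i\tau F_2-\Lambda F_1-i\tau A\,\cC^*\cC q .
\]
Let $q^\perp$ be the part of $q$ with spectrum in $\big||\xi|-\tau^2\big|>1/4$. The operator $\cC^*$ has order $-1/4$, and $(\jp\xi/\jp\tau^2)^{\pm1}\les\jp{|\xi|-\tau^2}$. Therefore
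\[
\|q^\perp\|_2+\jp\tau^{1/2}\|q^\perp\|_{H^{-1/4}}\les\jp\tau\|F\|_2+A\jp\tau^{1/2}\|\cC q\|_2 .
\]
By~\eqref{obs} with $\omega=\tau^2$, the same bound holds for $\|q-q^\perp\|_2$. The two equations express $\tau\eta$ and $\Lambda\eta$ in terms of $q$ and $F$, and give
$\|\eta\|_2\les\|q\|_2+\|F\|_2+A\|\cC q\|_2$. Altogether $\|U\|_2\les A\jp\tau\|F\|_2$. Since $\cA$ has compact resolvent, $\|(i\tau-A\cA)^{-1}\|\les\jp\tau$ uniformly in $A\ge1$.

The theorem of Borichev and Tomilov~\cite{BT} states that, if the generator $\mathsf A$ of a bounded semigroup on a Hilbert space satisfies $\|(i\tau-\mathsf A)^{-1}\|\les\jp\tau$ for all real $\tau$,
then $\|e^{t\mathsf A}\mathsf A^{-1}\|\les1/t$. We apply it to the orthogonal sum of the operators $A\cA$ over all $A\ge1$, and obtain $\|S_1(t)\cA^{-1}\|\les A^2/t$.
The operator $\cA\colon H^{s+1/2}\to H^s$ and its inverse, which is explicit, have norm $O(A)$. Taking powers and interpolating, we get
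$\|S_1(t)\|_{H^{s+j/2}\to H^s}\les A^Ct^{-j}$ for $s\ge0$ and integers $j\ge0$. In the original variables,
\begin{equation}\label{hom}
\|S(t)h\|_{\dot H^s}\les A^C(L/t)^j\|h\|_{\dot H^{s+j/2}} .
\end{equation}
This proves $(i)$.

\step{Step 2: geometric optics.}
Fix a small $\kappa>0$. In the rescaled variables, let $h$ have frequency $\ell\gtrsim1$ and let $0\le t\le L^\kappa\ell^{1/2}$. Set
\[
b_t(x,\xi)=\exp\Big(-A\int_0^{r}\chi_0^2\Big(x-r'\frac{\xi}{|\xi|}\Big)dr'\Big),\qquad r=\frac t{2|\xi|^{1/2}} .
\]
This symbol solves $\partial_tb+\nabla_\xi|\xi|^{1/2}\cdot\nabla_xb+\frac A2\chi_0^2|\xi|^{-1/2}b=0$. For $|\xi|\sim\ell$ it satisfies
\begin{equation}\label{symb}
|\partial_x^\alpha\partial_\xi^{\alpha'}b_t|\les L^{3\kappa(|\alpha|+|\alpha'|)}\ell^{-|\alpha'|}\,b_t .
\end{equation}
The equation is $\partial_tv+i\Lambda v+\frac A2\cC^*\cC(v-\bar v)=0$, and $\cC^*\cC$ has principal symbol $\chi_0^2|\xi|^{-1/2}$. Let
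\[
v_0=b_t(x,D)e^{-it\Lambda}h,\qquad v_1=\frac A{4i}\Lambda^{-1}\cC^*\cC\,\bar v_0 .
\]
By the symbolic calculus, the three functions
\[
\Big(\partial_t+i\Lambda+\frac A2\cC^*\cC\Big)v_0,\qquad(\partial_t+i\Lambda)v_1-\frac A2\cC^*\cC\bar v_0,\qquad A\,\cC^*\cC v_1
\]
are $O(L^{C\kappa}\ell^{s-3/2}\|h\|_2)$ in $H^s$. Here $C$ depends on $s$ but not on $\kappa$. Moreover $v_1=O(L^{C\kappa}\ell^{s-1}\|h\|_2)$ in $H^s$.
We let $S_1(t)$ act as the identity on constants. Duhamel's formula and Step~1 give
\begin{equation}\label{WKB}
\|S_1(t)h-b_t(x,D)e^{-it\Lambda}h\|_{H^s}\les L^{C\kappa}\ell^{s-1}\|h\|_2 .
\end{equation}
In the original variables, this covers the times $t\le T_\lambda=L^{1+\kappa}\lambda^{1/2}$. For $t\ge T_\lambda$, \eqref{hom} with large $j$ gives
\begin{equation}\label{late}
\|S(t)h_\lambda\|_{H^s}\les L^{-n}(T_\lambda/t)^n\jp\lambda^s\|h_\lambda\|_2\qquad\text{for every }n .
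\end{equation}

\step{Step 3: dispersion.}
We use the original variables, and set $\theta=1-2/p\ge3/4$. By~\eqref{symb}, the operator $b_t(x,D)$ has norm $O(L^{C\kappa})$ on functions of frequency $\lambda$ in $W^{10,p}$.
By the Sobolev embedding, the error in~\eqref{WKB} is $O(L^{C\kappa-1}\lambda^{\theta-1}\jp\lambda^{10}\|h_\lambda\|_2)$ in $W^{10,p}$. Together with~\eqref{late}, this gives for $\tau\ge0$
\begin{equation}\label{red}
\|w^{-1}S(t)h_\lambda\|_{L^2(\tau,\infty;W^{10,p})}\les L^{C\kappa}\jp\lambda^{12+M/2}\Big(\|e^{-it\Lambda}h_\lambda\|_{L^2(\tau,T_\lambda;L^p)}+L^{-1/2}\|h_\lambda\|_2\Big).
\end{equation}
The Hessian of $|\xi|^{1/2}$ is nondegenerate. So on $\R^2$ the kernel of $e^{-it\Lambda}$ at frequency $\lambda$ is $O(\lambda^2\jp{\lambda^{1/2}t}^{-1})$. It is $O(\lambda^2(\lambda|x|)^{-4})$ for
$|x|\gg\lambda^{-1}+|t|\lambda^{-1/2}$. For $|t|\le T_\lambda$, only $O(L^{2\kappa})$ periods lie outside the latter region. Periodizing and interpolating with $L^2$, we get
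\[
\|e^{-it\Lambda}h_\lambda\|_p\les L^{2\kappa}\lambda^{2\theta}\jp{\lambda^{1/2}t}^{-\theta}\|h_\lambda\|_{p'}\qquad(|t|\le T_\lambda).
\]
By the $TT^*$ argument and Young's inequality, the first term in the bracket of~\eqref{red} is $O(L^{1/p+C\kappa}\lambda^{\theta/2+1/4}\|h_\lambda\|_2)$.
By Bernstein's inequality it is also $O(L^{2\kappa}\jp\lambda^2\tau^{-1/4}\|h_\lambda\|_1)$. Now $\theta/2+1/4\ge1/2$ and $L^{-1/2}\les\lambda^{1/2}$, and there are $O(\log L)$ dyadic frequencies below $1$.
Summing over $\lambda$ and taking $\kappa$ small in terms of $p$, we obtain $(ii)$.

\step{Step 4: absence of reflection.}
Assume that $\|(\eta_1,\psi_1)\|_{W^{5,1}}=1$. Then $h_\lambda$ and $\Pi h_\lambda$ are $O(\lambda\jp\lambda^{-3})$ in $H^1$. By $(i)$, we may discard the frequencies outside $L^{-3/4}\le\lambda\le L$.
We return to the rescaled variables, so that $L^{1/4}\le\ell\le L^2$ and $\eta_1,\psi_1$ are supported in $|x'|\le L^{-1/2}$.

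Let $t\le L^\kappa\ell^{1/2}$. By~\eqref{WKB} and the symbolic calculus, we may replace $\mathsf MS_1(t)$ by $b_t(x,D)\mathsf Me^{-it\Lambda}$. In the original variables this costs $O(L^{C\kappa-1})$.
It then suffices to show that, for $x\in W_1$ and $|x'|\le L^{-1/2}$,
\begin{equation}\label{images}
\sum_{\varsigma\in\Gamma}\int e^{i(x-\varsigma x')\cdot\xi-it|\xi|^{1/2}}\big(b_t(x,\xi)-1_{\varsigma={\rm id}}\big)\varphi(\xi/\ell)\,d\xi=O(L^{-n})\quad\text{for every }n,
\end{equation}
where $\varphi$ is any fixed function in $C_c^\infty(\R^2\setminus0)$.

The gradient of the phase is $x_*-\varsigma x'$, where $x_*=x-r\xi/|\xi|$ is the point from which the ray started. We split the integral by a smooth cut-off.
Where $|x_*-\varsigma x'|\ge(1-\delta)/4$, each integration by parts gains $L^{C\kappa}/\ell\le L^{-1/8}$. It also gains a factor $1/|\varsigma x'|$ when $|\varsigma x'|\gg L^\kappa$, so these terms have a negligible sum.
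There remain $O(L^{2\kappa})$ terms, on whose support $|x_*-\varsigma x'|\le(1-\delta)/2$.

If $\varsigma={\rm id}$, then $x$ and $x_*$ both lie in the convex set $W_1$, where $\chi_0=0$. So $b_t=1$ and the integrand vanishes.
If $\varsigma\ne{\rm id}$, then $\varsigma0\in2\mathbb Z^2\setminus0$, and $x_*$ lies outside $Q_1$. The segment $[x_*,x]$ crosses the layer along the wall where $\chi_0=1$. Hence
\[
b_t\le e^{-cA}=e^{-c(\log L)^2},
\]
and~\eqref{images} follows.

Finally, let $t\ge L^\kappa\ell^{1/2}$. The damped wave is negligible by~\eqref{late}. The free wave is negligible in $W_1$, because $r\gtrsim L^\kappa$ and its phase is not stationary there.
Summing over the $O(\log L)$ frequencies proves $(iii)$.\qed

\end{document}
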